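# Quasi-isometric and bilipschitz classification of nilpotent groups with a rigid cone or two generators

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Dymarz [Dy] found the first finitely generated groups that are quasi-isometric but not bilipschitz equivalent. By Whyte [Wh], such groups must be amenable. The underlying problem is to classify natural amenable groups under both relations. For nilpotent groups, the quasi-isometric half is a long-standing conjecture.

**Conjecture.** Quasi-isometric simply connected nilpotent Lie groups are isomorphic.

**Previous results.** Pansu [Pa] proved that the graded algebra $\operatorname{gr}\mathfrak g=\bigoplus\mathfrak g^j/\mathfrak g^{j+1}$ of the lower central series is a quasi-isometry invariant. This settles the conjecture in class at most two. In higher class, further invariants separate some groups with the same graded algebra: Betti numbers (Shalom [Sh]), the real cohomology ring (Sauer [Sa], Gotfredsen–Kyed [GK], Antonelli–Young [AY]), and Dehn functions (Llosa Isenrich–Pallier–Tessera [LPT]).

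Answering a question in [BK], Burago [Bu] recently found a nilpotent Lie group containing lattices that are not bilipschitz equivalent. His proof uses [MST] and a computation in the cohomology ring of that group.

The preprint [Da] claims the conjecture by asserting that integrable measure equivalence determines the Mal'cev completion. That assertion contradicts the theorem of Delabie–Llosa Isenrich–Tessera [DLT], and we do not use it.

**New results.** Call a Carnot algebra $\mathfrak c=V_1\oplus\dots\oplus V_s$ *rigid* if $\operatorname{ad}Y$ has complex rank at least two for every nonzero $Y\in V_1\otimes\mathbb C$.

**Theorem A.** *Let $G,H$ be simply connected nilpotent Lie groups. Suppose that $\operatorname{gr}\mathfrak g$ is rigid, or that $\mathfrak g$ is generated by two elements. If $G$ and $H$ are quasi-isometric, then they are isomorphic.*

**Theorem B.** *With $G,H$ as in Theorem A, lattices $\Gamma<G$ and $\Lambda<H$ are bilipschitz equivalent if and only if there is an isomorphism $\rho:G\to H$ such that $\rho(\Gamma)$ and $\Lambda$ have the same covolume.*

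There is no restriction on dimension or nilpotency class, and Theorem A does not require lattices. The scope of the hypothesis is as follows.

* **Rigidity is a generic condition on the first bracket.** If $\mathfrak c/\mathfrak c^3$ is rigid, so is $\mathfrak c$. Put $d=\dim V_1$ and $m=\dim V_2$. Requiring $[Y,V_1]\subset\mathbb CZ$ imposes $(d-1)(m-1)$ conditions, while the two lines vary in dimension $d+m-2$. Thus for $d\ge4$ and $m\ge3$, a Zariski dense open set of brackets $\Lambda^2V_1\to V_2$ forces rigidity, whatever the deeper structure.
* **All filiform groups are covered**, since they have two generators.
* **All unitriangular groups are covered.** For $UT_n$ with $n\ge4$, a nonzero element of $V_1\otimes\mathbb C$ of rank at most one would degenerate under the diagonal torus to a simple root vector. These have rank $n-2$.

The image of $|\det|$ on the real algebraic group $\operatorname{Aut}\mathfrak g$ is $\mathbb R_{>0}$ or $\{1\}$. Theorem B therefore gives a dichotomy: either all lattices in $G$ are bilipschitz equivalent, or covolume is a complete bilipschitz invariant. Burago's group has two generators and is an instance of the second case.

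We do not prove the whole conjecture. It remains open for groups of class at least three that need at least three generators and have a nonrigid graded algebra.

**Method.** Section 3 shows that some limit of translates of a quasi-isometry approaches a graded isomorphism uniformly, at a power rate. We call such a map *flat*. Sections 4 and 5 show, for arbitrary nilpotent groups, that a flat quasi-isometry forces an isomorphism.

The use of an extremal derivative is inspired by [BK, MST], and the excess decay argument follows the usual blow-up method of regularity theory. The ergodic framework comes from [Sh, AY]. The minimal ideal in Section 4 is a variant of Zimmer's algebraic hull.

## 2. Flat quasi-isometries

Identify each group with its Lie algebra by the exponential map, so that the identity is $0$. Distances $d$ are left-invariant and Riemannian. Lie algebra elements act on functions as left-invariant vector fields.

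Let $f:G\to H$ be a quasi-isometry. By Pansu's theorem, we may identify both $\mathfrak g$ and $\mathfrak h$ linearly with one Carnot algebra $\mathfrak c$, so that all three brackets agree up to terms of higher degree. The identification of $\mathfrak h$ may be changed by any graded automorphism. Put
$$|g|=\max_j\|g_j\|^{1/j},\qquad B=\{|g|\le1\},$$
and let $\|\cdot\|_B$ be the supremum norm on $B$. Recall that $1+|g|\asymp1+d(0,g)$.

Let $\delta_r$ be a one-parameter group of graded automorphisms of $\mathfrak c$, diagonal in an orthonormal basis with eigenvalues $r^a$, $a\ge1$. Suppose that the rescaled brackets $\delta_r^{-1}[\delta_r\cdot,\delta_r\cdot]$ of $\mathfrak g$ and $\mathfrak h$ converge to that of $\mathfrak c$ as $r\to\infty$. The standard dilations have this property, with error $O(1/r)$. Set
$$f_{x,r}(g)=\delta_r^{-1}\big(f(x)^{-1}f(x\,\delta_rg)\big).$$
We call $f$ **flat** if, for some such identifications and dilations and some $\theta>0$,
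$$\sup_x\|f_{x,r}-I\|_B=O(r^{-\theta}).$$
The same estimate then holds on every bounded set. Decreasing $\theta$, we assume that $\theta\le1$ and that the rescaled brackets converge at rate $O(r^{-\theta})$.

**Theorem C.** *If there is a flat quasi-isometry between simply connected nilpotent Lie groups $G$ and $H$, then there is an isomorphism $\mathfrak g\to\mathfrak h$. It can be chosen to have determinant one in the above identifications.*

A compactly supported probability measure on $H$ has a unique *barycenter* $m$, defined by requiring $\log(m^{-1}h)$ to have mean zero. Solving along the central series shows that $m$ is a polynomial in the structure constants and finitely many moments. Barycenters commute with left translations and homomorphisms.

We may take $f$ Borel and replace $f(x)$ by the barycenter of $f(xg)$ against a smooth compactly supported density in $g$. This moves $f$ a bounded distance and preserves flatness. Thus we assume that $f$ is smooth and that $f^{-1}df$ and all its left-invariant derivatives are bounded.

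## 3. Existence of flat quasi-isometries

**Proposition 3.1.** *If $\mathfrak c$ is rigid, or has two generators and class at least three, then some locally uniform limit of the translates $f_{x,1}$ is flat.*

Until the end of §3.5, $\delta_r$ denotes the standard dilations.

Let $\mathcal F$ be the set of locally uniform limits of $f_{x,r}$ as $r\to\infty$, with $x$ allowed to vary. It is a compact family of uniformly bilipschitz homeomorphisms of the Carnot group, and it is closed under $F\mapsto F_{x,r}$. By [Pa], every $F\in\mathcal F$ is differentiable almost everywhere. Its derivatives belong to the compact set $\mathcal A$ of graded automorphisms in $\mathcal F$.

In §§3.1–3.4 we assume that $\mathfrak c$ is rigid.

### 3.1. The linear equation

For $v:\mathfrak c\to\mathfrak c$, let $\nabla_Xv=Xv+[X,v]$. This connection has zero curvature. Define
$$\mathcal Lv=\big(Xv_{j+1}+[X,v_j]\big)_{X\in V_1,\ j\ge1}.$$
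The next lemma is a form of Tanaka's finiteness theorem [Ta].

**Lemma 3.2.** *Every left-invariant derivative of $v$ of sufficiently high order is a left-invariant differential expression in $\mathcal Lv$. In particular, distributional solutions of $\mathcal Lv=0$ are polynomials.*

*Proof.* Let $M$ be the quotient of $U(\mathfrak c)\otimes\mathfrak c^*$ by the left submodule generated by the components of $\mathcal L$. It is finitely generated and graded. We must show that it is finite-dimensional.

Suppose that $M/\mathfrak c^2M$ is infinite-dimensional. The Nullstellensatz gives nonzero $\zeta\in V_1^*\otimes\mathbb C$ and $y\in\mathfrak c\otimes\mathbb C$ with
$$\zeta(X)y_{j+1}=-[X,y_j]\qquad(X\in V_1).$$
Then $y_1\ne0$. The elements of $V_1$ act by commuting operators on the span of the $y_j$, so $[\mathfrak c^2,y_1]=0$. Hence $\operatorname{ad}y_1$ has rank at most one, a contradiction.

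Now descend through a full flag of graded ideals in $\mathfrak c^2$. At each step we have a graded quotient $M'$ of $M$ and a homogeneous $Z\in\mathfrak c^2$ acting centrally on it, with $M'/ZM'$ finite-dimensional. So $M'$ is finitely generated over $\mathbb R[Z]$. On the finite-dimensional module $M'/(Z-1)M'$, the element $Z$ acts as the identity and has trace zero. That module therefore vanishes. Thus $M'$ is a torsion $\mathbb R[Z]$-module, hence finite-dimensional. ∎

### 3.2. Decay of the excess

For $p=(x,r)$ with $r\ge1$, let
$$\mathcal E(p)=\min_A\|f_p-A\|_B,$$
where $A$ ranges over graded endomorphisms of $\mathfrak c$, and let $A_p$ be a minimizer. Both are uniformly bounded.

A graded endomorphism is a polynomial function of its restriction to $V_1$. Comparing first layers on overlapping boxes therefore gives
$$\|A_{x,r}-A_{y,t}\|\le C\big(\mathcal E(x,r)+\mathcal E(y,t)\big)\tag{3.1}$$
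whenever $1/2\le t/r\le2$ and $|x^{-1}y|\le c_0r$, for a small constant $c_0$.

Call $(y,t)$ an *$M$-neighbor* of $(x,r)$ if $r/M\le t\le Mr$ and $d(x,y)\le Mr$.

**Lemma 3.3.** *There is $M\ge2$ with the following property. If $M/r\le E\le1/M$ and all $M$-neighbors of $p=(x,r)$ have excess at most $E$, then $\mathcal E(p)\le E/2$.*

*Proof.* Take counterexamples $p_n,E_n$ with $M_n\to\infty$. The $A_{p_n}$ accumulate only in $\mathcal A$. Using the Carnot product, write
$$A_{p_n}^{-1}f_{p_n}(x)=x\cdot u_n(x).$$
The rescaled group laws differ from the Carnot law by $o(E_n)$ on bounded sets.

Fix a rescaled position $x$ and scale $t$, and put $L(x,t)=1+|\log t|+\log(1+|x|)$. A chain of $O(L(x,t))$ applications of (3.1) shows that the approximating endomorphism there differs from $A_{p_n}$ by $O(E_nL(x,t))$. Hence, for $|g|\le t$ and with $*$ the rescaled product of $G$,
$$u_n(x*g)=g^{-1}u_n(x)g\cdot\delta_t\,O\big(E_nL(x,t)\big)+o(E_n).$$
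So $u_n/E_n$ is locally bounded and asymptotically equicontinuous. A subsequence converges locally uniformly to a function $v$ with $v(0)=0$ and
$$\big\|\delta_t^{-1}\big(v(xg)-\operatorname{Ad}(g^{-1})v(x)\big)\big\|\le C\,L(x,t)\qquad(|g|\le t).\tag{3.2}$$

Taking $g=tX$ with $X\in V_1$ and $t\to0$ gives $\mathcal Lv=0$. Thus $v$ is a polynomial. Taking $x=0$ and letting $t\to0$ and $t\to\infty$ shows that $v_j$ is homogeneous of degree $j$.

Consequently $\nabla_Xv$ is a constant in $V_1$ for each $X\in V_1$. Since $\nabla$ has zero curvature, $\partial=\nabla v$ is a constant graded derivation. Together with $v(0)=0$, this forces
$$v(x)=\tfrac{d}{d\epsilon}\big|_{\epsilon=0}\,x^{-1}\cdot e^{\epsilon\partial}x.$$
The competitor $A_{p_n}e^{E_n\partial}$ now gives $\mathcal E(p_n)=o(E_n)$, a contradiction. ∎

Call $(x,r)$ *bad* if $r\le M^2$ or $\mathcal E(x,r)>1/M$. Induction gives:
$$\text{if no bad point is within $k$ neighbor steps of $p$, then }\mathcal E(p)\le2^{-k}/M.\tag{3.3}$$
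Here the hypothesis forces $r>M^{k+2}$, which supplies the lower bound on $E$ required by Lemma 3.3.

### 3.3. An extremal derivative

Choose $A_0\in\mathcal A$ whose restriction to $V_1$ has maximal Hilbert–Schmidt norm. On $V_1$, every $A\in\mathcal A$ satisfies $\|A-A_0\|^2\le2\langle A_0,A_0-A\rangle$. Change the identification of $\mathfrak h$ so that $A_0=I$. We obtain a linear functional $\lambda$ on $\operatorname{End}V_1$ with
$$\|(A-I)|_{V_1}\|^2\le\lambda\big((A-I)|_{V_1}\big)\qquad(A\in\mathcal A).\tag{3.4}$$

**Lemma 3.4.** *If $F\in\mathcal F$ and $\|F_{0,t}-I\|_B=O(t^{-c})$ as $t\to\infty$, for some $c>0$, then $F=I$.*

*Proof.* Let $\alpha$ be the horizontal derivative of $F_1(x)-x_1$. By (3.4), $\lambda(\alpha)\ge\|\alpha\|^2$ almost everywhere. Let $m(R)$ be the mean of $\lambda(\alpha)$ over the Carnot–Carathéodory ball $\mathsf B_R$. Integration by parts against a cutoff gives $m(R)=O(R^{-c})$.

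Suppose that $\alpha\not\equiv0$. Maximizing $R^{c/2}m(R)$ over $[n,\infty)$ gives $R_n\to\infty$ such that $m_n=m(R_n)>0$ and
$$m(LR_n)\le L^{-c/2}m_n\qquad(L\ge1).\tag{3.5}$$
Let $F_n=F_{0,R_n}$, with corresponding derivative $\alpha_n$. Put $u_n(x)=x^{-1}F_n(x)$ and $z_n(x)=F_n(x)x^{-1}$. Both tend to zero locally uniformly. Differentiating along horizontal lines gives, locally and for $X\in V_1$,
$$z_n^{-1}Xz_n=\operatorname{Ad}(x)\alpha_nX,\qquad \nabla_Xu_n=\alpha_nX+O(\|u_n\|\|\alpha_n\|).\tag{3.6}$$

We use the horizontal Poincaré inequality and the local compactness of the horizontal Sobolev embedding into $L^2$ [Je, Fo]. Multiply $F_n$ on the left by the inverse of the mean of $z_n$ over $\mathsf B_1$. The new mean is $O(m_n)$, and $u_n/\sqrt{m_n}$ subconverges in $L^2_{\rm loc}$ to some $v$.

By (3.6), $\mathcal Lv=0$, so $v$ is a polynomial. By (3.5), the mean square of the horizontal derivative of $v_1$ over $\mathsf B_L$ tends to zero as $L\to\infty$. That derivative therefore vanishes, and $\nabla v=0$. So $\operatorname{Ad}(x)v(x)$ is constant, and our normalization gives $v=0$.

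The error in (3.6) is now $o(m_n)$ in $L^1_{\rm loc}$. Thus $\mathcal L(u_n/m_n)\to0$ in distributions. The nonnegative measures $\lambda(\alpha_n)/m_n$ have a weak subsequential limit, and Lemma 3.2 shows that this limit is a polynomial. By (3.5), its means over large balls tend to zero, so it vanishes. But each of these measures has mean one over $\mathsf B_1$, a contradiction.

Hence $\alpha=0$, and the first identity in (3.6) gives $F=I$. ∎

### 3.4. Proof of Proposition 3.1 in the rigid case

Choose $R_n\to\infty$ and $x_n$ with $f_{x_n,R_n}\to I$. Among bad points $(y,r)$ with $r\le R_n$, choose $(y_n,r_n)$ maximizing
$$\sqrt{rR_n}-d(y,x_n)$$
to within $1$. Since $(x_n,1)$ is bad, $d(y_n,x_n)\le R_n$. Since $f_{x_n,R_n}\to I$, it follows that $r_n/R_n\to0$.

Every bad point $(y,r)$ with $9r_n\le r\le R_n$ satisfies
$$d(y,y_n)\ge\tfrac13\sqrt{rR_n}.\tag{3.7}$$
In $k$ neighbor steps from $(y_n,t)$, the scale changes by a factor at most $M^k$ and the position moves by at most $2M^kt$. So (3.3) and (3.7) give $c>0$ with
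$$\mathcal E(y_n,t)\le C(r_n/t)^c+C(t/R_n)^c\qquad(r_n\le t\le R_n).$$
Sum (3.1) over dyadic scales up to $R_n/L$, use $f_{y_n,R_n/L}\to I$, and then let $L\to\infty$. For every $t\ge1$ we obtain
$$\limsup_n\|f_{y_n,tr_n}-I\|_B\le Ct^{-c}.\tag{3.8}$$

If $r_n\to\infty$ along a subsequence, then Lemma 3.4 gives $f_{y_n,r_n}\to I$ along it. This contradicts badness, so $r_n$ is bounded.

Let $f'$ be a limit of the $f_{y_n,1}$. By (3.7) and (3.3), its excess at $(y,r)$ is $O(r^{-c})$, uniformly in $y$. By (3.1), its approximating endomorphisms converge at this rate to a limit independent of $y$. By (3.8), the limit is $I$. Thus $f'$ is flat. ∎

### 3.5. Two generators

Suppose that $\dim V_1=2$, $s\ge3$, and $\mathfrak c$ is not rigid. An element $Y_1$ of rank one centralizes $\mathfrak c^2$. Since $V_3\ne0$, we may take $Y_1$ real. It follows that $\mathfrak c$ is the model filiform algebra, with basis $X,Y_1,\dots,Y_s$ and nonzero brackets $[X,Y_j]=Y_{j+1}$. Write $x,y_1,\dots,y_s$ for the coordinates.

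By Xie's theorem [Xi], every bilipschitz homeomorphism of this group fixing $0$ is a diagonal automorphism composed with a *shear* $g\mapsto g\cdot\sum_j\phi_j(x(g))Y_j$.

Let $\Theta_\mu$ be the automorphism fixing $X$ and multiplying every $Y_j$ by $\mu\ge1$. Put $f^\mu_p=\Theta_\mu^{-1}f_p\Theta_\mu$. In these coordinates, the rescaled laws have error $O(\mu/r)$ and shears are divided by $\mu$. So for large $r$, every $f^\mu_p$ is within $C/\mu$ of a fixed compact set of diagonal automorphisms. From now on we measure excess using diagonal automorphisms.

**Claim.** *If $v(0)=0$ and $v$ satisfies (3.2), then $v$ is the field of a diagonal derivation plus a field $\sum_j\phi_j(x)Y_j$.*

Write $v=aX+\sum b_jY_j$. The equation $\mathcal Lv=0$ reads
$$Xb_{j+1}=-b_j,\qquad Y_1b_2=a,\qquad Y_1b_j=0\quad(j\ge3).$$
Thus $a=Y_2b_3$ and $b_1=X^2b_3$. Commuting derivatives gives $Y_1a=0$ and $Y_1^3b_1=0$. By (3.2), $b_1$ is affine on each $Y_1$-line. Two such lines diverge at rate $O(t^{1/2})$, so all the slopes equal one constant $\beta$.

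The functions $a$ and $b_1-\beta y_1$ are therefore $Y_1$-invariant. By Vandermonde's determinant, a fixed element of $\operatorname{span}(Y_j)$ can be written as
$$\sum_{i=1}^sT_i\operatorname{Ad}(\exp(itX))Y_1,\qquad T_i=O(t^{-s}).$$
By (3.2), right translation by this element changes the two functions by $O(t|\log t|)$. Letting $t\to0$ shows that they depend only on $x$.

Now $Y_2b_2=a'+\beta$ and $Y_3b_2=a''$. But $b_2$ grows sublinearly along $Y_3$-lines, so $a''=0$. Subtracting a diagonal derivation makes $a=\beta=0$. The displayed equations then show that every $b_j$ depends only on $x$. This proves the claim.

Repeat the blow-up in Lemma 3.3, using the claim in place of Lemma 3.2. Fix a compact set of diagonal approximants. The constant in (3.2) depends only on this set, so a fixed $\Theta_L$ makes the shear part of every limit as small as we wish. We obtain $L,C$ such that, for all sufficiently large $M$:

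> If $M\mu/r\le E\le1/M$ and the $f^\mu_q$ are within $E$ of such approximants at all $M$-neighbors $q$ of $p$, then $f_p^{L\mu}$ has excess at most $E/2$. Its approximant moves by at most $CE$.

Start with $E=1/M$ and a large $\mu_0$, and iterate. The total movement is at most $2C/M$, so the approximants stay in a prescribed compact neighborhood of the initial set. For some $r_0,M_1$, the excess of $f_p^{\mu_0L^k}$ is at most $2^{-k}/M$ whenever $r\ge r_0M_1^k$.

For small $\epsilon>0$, the excess for the dilations $\delta_r\Theta_{r^\epsilon}$ therefore decays uniformly at a power rate. As in (3.1), the approximants converge at that rate to one diagonal automorphism. After changing the identification by this automorphism, $f$ is flat. This completes the proof of Proposition 3.1. ∎

## 4. From flatness to an isomorphism

Let $f$ be flat, with no assumption on $\mathfrak c$. Let $\Omega$ be the compact closure of $\{f_{x,1}\}$ in $C^\infty(G,H)$. The group $G$ acts on it by $(F\cdot g)(y)=F(g)^{-1}F(gy)$. Choose an ergodic invariant probability measure.

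Let $\mathcal S$ be the algebra of functions on $\Omega$ all of whose $\mathfrak g$-derivatives lie in every $L^p$, $p<\infty$. The cocycle $c(F,g)=F(g)$ has derivative $\omega\in\mathcal S\otimes\operatorname{Hom}(\mathfrak g,\mathfrak h)$, which satisfies
$$X\omega(Y)-Y\omega(X)-\omega([X,Y])+[\omega(X),\omega(Y)]=0.\tag{4.1}$$
A *gauge* $u\in\mathcal S\otimes\mathfrak h$, viewed as $H$-valued, replaces $c$ by $u(F)^{-1}c(F,g)u(F\cdot g)$ and $\omega$ by
$$\omega^u=\operatorname{Ad}(u)^{-1}\omega+u^{-1}du.$$
Flatness gives, for every $p<\infty$ and uniformly for bounded $g$,
$$\|\delta_r^{-1}c(\cdot,\delta_rg)-g\|_p=O(r^{-\theta}).\tag{4.2}$$
This estimate survives every gauge change.

Choose an ideal $\mathfrak k\subset\mathfrak h$ of least dimension such that some $\omega^u$ is constant modulo $\mathfrak k$, and replace $\omega$ by that $\omega^u$. The next section proves the main step.

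**Proposition 4.1.** $[\mathfrak k,[\mathfrak k,\mathfrak k]]=0$.

To deduce Theorem C, we need a form of the standard vanishing of reduced cohomology used in [Sh].

**Lemma 4.2.** *Let $M$ be a finite-dimensional nilpotent $\mathfrak g$-module. A cocycle of mean zero with coefficients in $\mathcal S\otimes M$ is an $L^2$-limit of coboundaries of cochains with $L^2$-smooth coefficients.*

*Proof.* Take invariant vectors along a full flag of ideals of $\mathfrak g$. This splits the mean-zero part of $L^2$ into finitely many subrepresentations. On each of them, some $Y\in\mathfrak g$ commutes with $G$ and has no kernel.

The Lie derivative $di_Y+i_Yd$ equals $Y$ plus a commuting nilpotent chain map. Hence some power $Y^m$ sends cocycles to coboundaries. The spectral projection of a cocycle to $\{|Y|>\epsilon\}$ is $Y^m$ applied to another cocycle, so it is a coboundary. Let $\epsilon\to0$. ∎

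*Proof of Theorem C.* Put $\phi=\int\omega$ and $\alpha=\omega-\phi$. Then $\alpha$ takes values in $\mathfrak k$. Averaging (4.1) gives
$$[\phi X,\phi Y]-\phi[X,Y]=-\int[\alpha X,\alpha Y]\in\mathfrak k^2.\tag{4.3}$$
By Proposition 4.1, both $\mathfrak k/\mathfrak k^2$ and $\mathfrak k^2$ are $\mathfrak g$-modules through $\phi$, and the bracket pairs the first with itself into the second.

Modulo $\mathfrak k^2$, the form $\alpha$ is a cocycle. By Lemma 4.2 it is a limit of coboundaries $du_n$. Therefore
$$\int[\alpha\wedge\alpha]=\lim_n\int[du_n\wedge\alpha]=\lim_nd\int[u_n,\alpha].$$
Coboundaries form a closed subspace of the finite-dimensional space $C^2(\mathfrak g,\mathfrak k^2)$. So the right side of (4.3) equals $-d\beta$ for some $\beta:\mathfrak g\to\mathfrak k^2$, and $\rho=\phi+\beta$ is a homomorphism.

Modulo $\mathfrak h^2$ we have $\rho(g)=\int c(\cdot,g)$. By (4.2), the induced map on $V_1$ is unipotent. Hence $\operatorname{gr}\rho$ is unipotent, and $\det\rho=1$. ∎

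Theorem A follows from Proposition 3.1, Theorem C, and Pansu's theorem in class at most two.

## 5. Proof of Proposition 4.1

Suppose that $\mathfrak k^3\ne0$. We will make $\omega$ constant modulo a smaller ideal.

We smooth $\omega$ at dyadic scales by successive gauges. One scalar component of these gauges approximately satisfies a transport equation or a heat equation. This lets us smooth over longer distances in certain directions. When no further stretching is possible, some component of $\omega$ can be removed by a single gauge.

### 5.1. An algebraic alternative

Let $\mathfrak q$ be the quotient of $\mathfrak h$ by an ideal maximal among those not containing $\mathfrak k^3$. Let $\mathfrak n$ be the image of $\mathfrak k$. Every nonzero ideal of $\mathfrak q$ contains $\mathfrak n^3$, so the center of $\mathfrak q$ is a line $\mathbb RZ=\mathfrak n^3$.

Let $\mathfrak q$ act on $\mathfrak n^*$ by $(Y\xi)(e)=-\xi([Y,e])$. Fix $\ell\in\mathfrak n^*$ with $\ell(Z)=1$. It generates this module.

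**Lemma 5.1.** *There are $X,W\in\mathfrak q$ satisfying one of the following:*

*(a) $W\ell=0$ and $[X,W]\ell\ne0$;*

*(b) $X^2\ell=W\ell\ne0$.*

*Proof.* If (a) fails, the radical of the form $\ell([\cdot,\cdot])$ on $\mathfrak n$ is an ideal. For $X\in\mathfrak n$, the functional $X^2\ell$ vanishes on this radical, so it equals $W\ell$ for some $W\in\mathfrak n$. If all these functionals were zero, $\ell([\cdot,[\cdot,\cdot]])$ would be alternating. It would then vanish by the Jacobi identity, contradicting $\ell(Z)=1$. ∎

### 5.2. Weights and towers

A *weight* on a finite-dimensional vector space is a function $w$, real except for $w(0)=\infty$, whose superlevel sets are subspaces. In a basis adapted to these subspaces, define the *$w$-norm at scale $r\ge1$* by
$$\Big\|\sum x_ie_i\Big\|=\max_i|x_i|r^{-w(e_i)}.$$
Other adapted bases give uniformly equivalent norms. For a functional put $w(\xi)=\max\{w(e):\xi(e)\ne0\}$, with value $-\infty$ at $\xi=0$.

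A *Lie weight* satisfies $w\ge1$ and $w([X,Y])\ge w(X)+w(Y)$. For a word $D=Y_1\cdots Y_k$, put $w(D)=\sum w(Y_i)$.

The dilations define Lie weights on $\mathfrak g$ and $\mathfrak h$. Let $w_0$ be the first, and let $b_0$ be the quotient of the second on $\mathfrak q$. Fix
$$\sigma=b_0(Z)-\theta\ge2.$$
For a Lie weight $b\ge b_0$ on $\mathfrak q$, define two weights on $\mathfrak n$ by
$$\hat\nu(e)=\sigma-\max\{b(D):(D\ell)(e)\ne0\},\qquad \nu=\min(\hat\nu,\,b-\theta).$$
The empty word is allowed. Then $\nu\le\hat\nu\le\sigma$ on nonzero vectors, and
$$\nu([Y,e])\ge b(Y)+\nu(e),\qquad b(e)\ge\nu(e)+\theta,\qquad \nu(D\ell)\le\sigma-b(D).\tag{5.1}$$
The first inequality also holds for $\hat\nu$. The $\hat\nu$-norm of $e$ is equivalent to the maximum of $|(D\ell)(e)|r^{b(D)-\sigma}$ over words in an adapted basis.

Scales $r,R,t$ now range over $1,2,4,\dots$. Our families of functions also depend on an accuracy parameter $\eta>0$, which we suppress. Given a Lie weight $w$ on $\mathfrak g$, we use the following notation.

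* $\phi_r\lesssim r^a$ means: for each $\gamma>0$ there is $\eta_0$ such that $\|\phi_r\|_p\le C_{\eta,p,\gamma}r^{a+\gamma}$ for all $\eta<\eta_0$ and all $p<\infty$.
* $\phi_r\prec r^a$ means: $D\phi_r\lesssim r^{a-w(D)}$ for every word $D$.
* $\phi_r$ is *bounded* if, for each small $\eta$, it is bounded in every $L^p$, $p<\infty$.
* $\phi_r$ is *slow* if $D\phi_r\lesssim r^{-1}$ for all sufficiently long words $D$.

For vectors and linear maps we use the indicated norms at scale $r$. By Hölder's inequality, these estimates can be multiplied. Note that $\phi_r\prec r^C$ implies that $\phi_r$ is slow.

Project $\omega$ to $\mathfrak q$. A *tower* is a family of gauges $U_r\in\mathcal S\otimes\mathfrak n$. Put
$$\omega_r=\omega^{U_r},\qquad v_r=U_r^{-1}U_{2r}.$$
Call a pair of Lie weights $(w,b)$ **admissible** if $w_0\le w\le\sigma w_0$, $b_0\le b\le\sigma b_0$, $\nu\ge0$, and some tower satisfies:

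* **(T1)** $v_r\prec1$ in the $\nu$-norm;
* **(T2)** $\omega_r\prec1$ in the operator norm from $w$ to $b$;
* **(T3)** for large $r$, $\int\omega_r$ has a right inverse of norm $\lesssim1$.

**Lemma 5.2.** *There is a maximal admissible pair.*

*Proof.* The last nonzero term of the $b_0$-filtration is central, so $b_0\le b_0(Z)$ on nonzero vectors. Thus for $b=b_0$ we have $\nu=b_0-\theta\ge0$.

By (4.2), the constant $\omega\bmod\mathfrak k$ has a linear lift $\tilde\rho:\mathfrak g\to\mathfrak h$ with $\delta_r^{-1}\tilde\rho\,\delta_r=I+O(r^{-\theta})$. Let $\chi_r$ be the dilates of a smooth compactly supported probability density. Define $U_r(F)$ as the barycenter of $c(F,g)\tilde\rho(g)^{-1}$ against $\chi_r(g)\,dg$. It lies in $\mathfrak k$.

The element $c(F,y)U_r(F\cdot y)$ is the barycenter of
$$c(F,g)\,\tilde\rho(y^{-1}g)^{-1}\quad\text{against}\quad\chi_r(y^{-1}g)\,dg.$$
In rescaled coordinates this equals $y+O(r^{-\theta})$ in every $L^p$, together with all $y$-derivatives. Projecting to $\mathfrak q$ gives (T1)–(T3) for $(w_0,b_0)$.

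Now consider a chain of admissible pairs. Its pointwise supremum is a pair of Lie weights. It is a uniform limit of members of the chain, as one sees by approximating its values on adapted bases. The weights $\nu$ also converge uniformly. Since (T1)–(T3) allow arbitrarily small losses in the exponent, a diagonal choice of towers shows that the supremum is admissible. Apply Zorn's lemma. ∎

Fix a maximal pair $(w,b)$, a tower for it, and adapted bases. Below, $\tau\in(0,\theta]$ is a constant that we decrease finitely many times.

### 5.3. Linearization

**Lemma 5.3.** *There is a surjective linear map $A:\mathfrak g\to\mathfrak q$, homogeneous in the chosen bases and independent of small $\eta$, such that*
$$\omega_r-A\prec r^{-\tau},\qquad b\big(A[X,Y]-[AX,AY]\big)\ge w(X)+w(Y)+\tau.$$

*Proof.* By (T1), (T2) and (5.1), $\omega_{2r}-\omega_r\prec r^{-\theta}$ in the norm from $w$ to $b$.

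Let $\phi_r$ be the coefficient of a basis vector $e$ in $D\omega_r(X)$, and put $k=b(e)-w(X)-w(D)$. Then $\phi_r\prec r^k$ and $\phi_{2r}-\phi_r\prec r^{k-\theta}$.

If $k>0$, summing from $r=1$ gives $\phi_r\lesssim r^{k-\min(k,\theta)}$. Only finitely many positive values of $k$ occur.

If $k\le0$, then $\phi_r$ converges with error $\lesssim r^{k-\theta}$. Its derivatives tend to zero, so the limit is constant by ergodicity. The limit vanishes if $k<0$, and also if $D$ is nonempty, since then $\phi_r$ has mean zero. The remaining limits define $A$. Surjectivity follows from (T3), and the bracket estimate follows from (4.1).

Finally, compare the connections $\omega_r$ for two small values of $\eta$. They differ by a gauge $U$ whose $b$-norm is $O(r^{-2\theta/3})$ in every $L^p$. By (T2) and the gauge formula, their difference is $dU+O(r^{-\theta/2})$. Since $\int dU=0$, they give the same $A$. ∎

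Let $\mathfrak g$ act on $\mathfrak n^*$ letter by letter through $A$. Put $\nabla_Yv=Yv+[AY,v]$ and
$$v^R=\sum_{r<R}v_r,\qquad h^R=\ell(v^R).$$
The gauge formula, (5.1) and Lemma 5.3 give
$$\omega_{2r}-\omega_r=\nabla v_r+E_r,$$
where $E_r\prec r^{-\tau}$ in the norm from $w$ to $\nu$. Summing,
$$\nabla v^R=(\omega_R-\tilde\rho)-(\omega_1-\tilde\rho)-\sum_{r<R}E_r.$$
Now iterate the identity $Y(\xi(v))=(Y\xi)(v)+\xi(\nabla_Yv)$. For every word $D$ we obtain
$$Dh^R=(D\ell)(v^R)+z_R+\sum_{r<R}e_r,\qquad z_R\prec R^C,\quad e_r\prec r^{\sigma-w(D)-\tau}.\tag{5.2}$$
Here $z_R$ collects the terms involving $\omega_R-\tilde\rho$. The terms involving $\omega_1-\tilde\rho$ are included in $e_1$.

The minimality of $\mathfrak k$ enters through the next lemma.

**Lemma 5.4.** *If $\xi\ne0$ and $\nu(\xi)<1$, then $\xi(v^R)$ is not the sum of a bounded sequence and a slow sequence.*

*Proof.* Since $\nu\ge1$ on $[\mathfrak q,\mathfrak n]$, the functional $\xi$ vanishes there. Therefore
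$$\xi(\omega_R-\tilde\rho)=\xi(\omega_1-\tilde\rho)+d\,\xi(v^R).$$
The left side is slow. Suppose that such a decomposition exists. Fix a small $\eta$, and let $u$ be a weak limit of the bounded part. Then $u$ lies in every $L^p$, and $\xi(\omega_1-\tilde\rho)+du$ is weakly annihilated by all words of some fixed length.

After mollifying along $G$, the spectral theorem shows that this form is $G$-invariant. Hence it is constant, and in particular $u\in\mathcal S$.

Pull $\xi$ back to $\mathfrak k$, and choose $e\in\mathfrak k$ with $\xi(e)=1$. The kernel of $\xi$ is an ideal of $\mathfrak h$, and $e$ is central modulo it. The gauge $(u+\xi(U_1))e$ makes the original $\mathfrak h$-valued connection constant modulo this smaller ideal. This contradicts the choice of $\mathfrak k$. ∎

### 5.4. Relations and a parametrix

A *relation of weight $a>0$* is a pair $(X,W)$ in $\mathfrak q$, not both zero, such that $2b(X)=a$ if $X\ne0$, $b(W)=a$ if $W\ne0$, and
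$$\nu\big((X^2-W)\ell\big)<\sigma-a.$$
Choose lifts $\tilde X,\tilde W$ under $A$ with the same weights, and put $P=\tilde X^2-\tilde W$.

We use the following classical facts. On the free nilpotent group of class $s$ with generators $x,y$ of degrees $1,2$, the operator $x^2-y$ and its transpose are hypoelliptic [Hö]. By [Fo, §§1–2], there is a homogeneous, locally integrable fundamental solution, smooth away from the identity. Convolution with its $y$-derivative is bounded on $L^p$ for $1<p<\infty$. Cutting off the fundamental solution gives
$$1=K(x^2-y)+\Phi.$$
Here $K$ and $\Phi$ are convolutions with compactly supported kernels, integrable and smooth respectively, and $yK$ is bounded on $L^p$. By transference [CW], this bound holds uniformly in all measure-preserving actions.

Apply this with $x\mapsto R^{a/2}\tilde X$ and $y\mapsto R^a\tilde W$. We get
$$h^R=R^aK_RPh^R+\Phi_Rh^R.\tag{5.3}$$
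The operators $K_R$ and $\Phi_R$ average translations by elements of bounded $w$-norm at scale $R$. They therefore preserve estimates of the form $\prec R^C$.

If $a<\sigma$, then after decreasing $\tau$, (5.2) gives $Ph^R-z_R\lesssim R^{\sigma-a-\tau}$. Put $h'_R=R^aK_Rz_R+\Phi_Rh^R$. Then
$$h^R-h'_R\lesssim R^{\sigma-\tau},\qquad (R^{w(Y)}Y)^Nh'_R\lesssim R^C\tag{5.4}$$
for each nonzero $Y\in\{\tilde X,\tilde W\}$ and every $N$. The exponent $C$ is independent of $N$.

### 5.5. Stretching

**Lemma 5.5.** *There is no relation of weight less than $\sigma$.*

*Proof.* Suppose that there is one. We construct a larger pair of weights.

**Step 1: the new weights.** Form a finite list of relations containing the given one. For each value $a<\sigma$ of $b$, include the relations $(0,W)$ with $W$ running through a basis of
$$\{W:b(W)\ge a,\ \nu(W\ell)<\sigma-a\}\quad\text{modulo}\quad\{b>a\}.$$
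Choose $\tau$ so that (5.4) holds for the whole list. Then take $\epsilon>0$ sufficiently small, and put $\epsilon'=\epsilon(1+\theta/\sigma)$.

Form a list of generators $Y_j$ of $\mathfrak g$ with assigned values $a_j$. It consists of:

* the adapted basis, with $a_j=w(Y_j)$;
* the nonzero lifts from our relations, with $a_j=(1+\epsilon)w(Y_j)$.

Let $\{w'\ge a\}$ be spanned by the iterated brackets of total assigned value at least $a$. Define $b'$ on $\mathfrak q$ in the same way, and let $\hat\nu',\nu'$ be its associated weights. Then
$$w\le w'\le(1+\epsilon)w,\qquad b\le b'\le(1+\epsilon)b,\qquad b'\ne b,\qquad |\nu'-\nu|=O(\epsilon).$$
The upper bounds $\sigma w_0$ and $\sigma b_0$ persist, because all the increased values are less than $\sigma$.

By Lemma 5.3, $A$ respects iterated brackets of generators up to a gain of $\tau$ in the old weight. This exceeds the change of weights when $\epsilon$ is small. Downward induction on $a$ shows that $A$ maps $\{w'\ge a\}$ onto $\{b'\ge a\}$.

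We claim that
$$\min\big(\hat\nu',(1+\epsilon')\nu\big)\le\nu'.\tag{5.5}$$
We must bound the left side at $e\ne0$ by $b'(e)-\theta$. This is immediate if $\hat\nu(e)\le b(e)-\theta$.

Otherwise $\nu(e)=b(e)-\theta<\hat\nu(e)$. Then $e$ is not central, so $\hat\nu(e)\le\sigma-1$ and $b(e)<\sigma$. For $e'\in\mathfrak n$ with $\ell([e,e'])\ne0$,
$$\nu(e')\le b(e')-\theta\le\sigma-\hat\nu(e)-\theta<\sigma-b(e).$$
So $(0,e)$ is a relation, and our choice of list gives $b'(e)\ge(1+\epsilon)b(e)$. Hence $(1+\epsilon')\nu(e)\le b'(e)-\theta$, which proves (5.5).

**Step 2: smoothing operators.** Consider the free nilpotent group of class $s$ on generators $y_j$. By Chow's theorem, some map $(s_i)\mapsto\prod_i\exp(s_iy_{j_i})$ is a submersion at some point. Near each coordinate of this point, choose a smooth compactly supported function with integral one and vanishing moments of orders $1,\dots,N-1$. The product of these functions pushes forward to a smooth compactly supported kernel.

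Let $S_t$ be the action of this kernel under $y_j\mapsto t^{a_j}Y_j$. It is a product of one-dimensional averages. Smoothness of the kernel and Taylor's formula give, respectively,
$$\|DS_t\phi\|_p\le Ct^{-w'(D)}\|\phi\|_p,\tag{5.6}$$
$$\|(1-S_t)\phi\|_p\le C\sum_j\inf_{\phi=\phi'+\phi''}\Big(\|(t^{a_j}Y_j)^N\phi'\|_p+\|\phi''\|_p\Big).\tag{5.7}$$
Put $\Delta_t=S_t-S_{2t}$, and write $\prec'$ for estimates using $w'$.

We also use Sobolev interpolation, applied on a unit ball of the rescaled group and integrated over $\Omega$. It bounds rescaled derivatives of order $k$ by the $(1-k/m)$-th power of the $L^p$ norm times the $(k/m)$-th power of the rescaled $W^{m,p}$ norm. In particular,
$$\phi_t\lesssim t^a\ \text{ and }\ \phi_t\prec't^C\quad\Longrightarrow\quad\phi_t\prec't^a.\tag{5.8}$$

Let $R(t)$ be the least dyadic number at least $t^{1+\epsilon'}$. If $\phi_r\prec r^C$ and $r\ge R(t)$, then (5.7) gives
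$$(1-S_t)\phi_r\lesssim r^C(t^{1+\epsilon}/r)^N.$$
Since $\epsilon'>\epsilon$, we can fix $N$ so large that these terms, and by interpolation all their rescaled derivatives, are $\lesssim r^{-1}$. The same holds with $S_{2t}$. We call such terms *negligible*. Only finitely many exponents $C$ are needed, and they do not depend on $N$.

**Step 3: the scalar estimate.** Apply (5.7) to $h^{R(t)}$. For a basis generator, split the sum defining $h^{R(t)}$ at $r=t$. Both parts contribute $\lesssim t^\sigma$. For a stretched generator, use (5.4) and $(1+\epsilon')(\sigma-\tau)\le\sigma$. The same argument applies to $S_{2t}$, and the terms with $r\ge R(t)$ are negligible. By (5.6) and (5.8),
$$\Delta_th^R\prec't^\sigma\qquad\text{uniformly for }R\ge R(t).$$

Given $R$, let $T$ be the largest dyadic number with $R(T)\le R$. Insert
$$h^R=(1-S_1)h^R+\sum_{t<T}\Delta_th^R+S_Th^R$$
into (5.2). Absorbing the first term into the term $t=1$, we get
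$$(D\ell)(v^R)=\sum_{t<T}\psi_t^R-\sum_{r<R}e_r+z'_R.\tag{5.9}$$
Here $\psi^R_t\prec't^{\sigma-w'(D)}$ uniformly in $R$, and $z'_R=DS_Th^R-z_R$ is slow. The word length required for slowness does not depend on $N$, and we take $N$ larger than it.

Suppose that $\nu'$ takes a negative value. Then there is a word $D$ in $\mathfrak g$ with $D\ell\ne0$ and $w'(D)>\sigma$. For small $\epsilon$ we have $w(D)>\sigma-\tau$. Both sums in (5.9) are then bounded, and $\nu(D\ell)<1$. This contradicts Lemma 5.4. Hence $\nu'\ge0$.

**Step 4: all components.** Let $w'(D)\le\sigma$. Apply $\Delta_t$ to (5.9) and let $R\to\infty$. The terms contribute as follows.

* The slow term tends to zero by (5.7).
* The terms $\psi^R_{t'}$ with $t'\le t$ contribute $\lesssim t^{\sigma-w'(D)}$.
* The terms with $t'>t$ gain a factor $(t/t')^N$ by (5.7), so their sum has the same bound.
* The terms $e_r$ with $r\ge R(t)$ are negligible.
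* The remaining $e_r$ contribute $\lesssim t^{\sigma-w'(D)}$, because $(1+\epsilon')(\sigma-w(D)-\tau)\le\sigma-w'(D)$.

Since $\Delta_t(v^R-v^{R(t)})$ is a sum of negligible terms, we conclude that $\Delta_tv^{R(t)}\lesssim1$ in the $\hat\nu'$-norm. By (T1) and $\nu\ge0$, the same holds in the $(1+\epsilon')\nu$-norm.

The norm for a minimum of two weights is equivalent to the maximum of their norms. So (5.5) and (5.8) give
$$\Delta_tv^{R(t)}\prec'1\quad\text{in the }\nu'\text{-norm}.\tag{5.10}$$

**Step 5: the new tower.** Define
$$U'_t=U_{R(t)}\exp\big(-S_tv^{R(t)}\big).$$
With $R=R(t)$ and $R'=R(2t)$, the Baker–Campbell–Hausdorff formula gives
$$(U'_t)^{-1}U'_{2t}=\Delta_tv^R+(1-S_{2t})(v^{R'}-v^R)+\text{brackets}.$$
The first term satisfies (5.10), and the second is negligible. By (5.1), each bracket gains a factor $t^{-\theta}$, while the changes of weight and scale cost $t^{O(\epsilon)}$. This proves (T1) for the new tower.

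The new connection is obtained from $\omega_R$ by the gauge $\exp(-S_tv^R)$. By Lemma 5.3, (5.1) and (5.6), it differs from $A$ by $\prec't^{-\tau+O(\epsilon)}$ in the new operator norm. By Step 1, $A$ is bounded and has a bounded right inverse in that norm. This proves (T2) and (T3).

Thus $(w',b')$ is admissible, contradicting maximality. ∎

### 5.6. The final contradiction

Take $X,W$ from Lemma 5.1. Since $\nu\ge0$, every word $D$ in $\mathfrak q$ with $D\ell\ne0$ has $b(D)\le\sigma$.

In case (a), $b(W)<b([X,W])\le\sigma$. So $(0,W)$ is a relation forbidden by Lemma 5.5.

In case (b), both $2b(X)$ and $b(W)$ are at most $\sigma$. If they differ, the smaller one is the weight of a relation $(X,0)$ or $(0,W)$. If they agree, $(X,W)$ is a relation. Lemma 5.5 therefore forces
$$2b(X)=b(W)=\sigma.$$

Put $\xi=W\ell\ne0$, so that $\nu(\xi)=0$. By (5.2), $\xi(v^R)-\tilde Wh^R$ is the sum of a bounded sequence and a slow sequence. Also $P\ell=0$, so $Ph^R=u_R+z_R$ with $u_R$ bounded and $z_R\prec R^C$. By (5.3),
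$$\tilde Wh^R=R^\sigma\tilde WK_Ru_R+R^\sigma\tilde WK_Rz_R+\tilde W\Phi_Rh^R.$$
The first term is bounded, by the $L^p$ bound for $yK$. The second is slow.

In the third term, split $h^R$ at $r=R^{1-c}$, where $c>0$ and $c\max w\le1/2$. The smaller scales contribute $\lesssim R^{-c\sigma}$, which is bounded.

For the larger scales, move a derivative $Y$ through the translations $g$ in $\Phi_R$. It becomes $\operatorname{Ad}(g^{-1})Y$, which has $w$-norm $O(R^{-1})$ at scale $R$. Its norm at any scale $r\in[R^{1-c},R]$ is therefore $O(R^{-1/2})$. Each derivative gains this factor, so the larger scales give a slow sequence.

Thus $\xi(v^R)$ is the sum of a bounded sequence and a slow sequence. This contradicts Lemma 5.4 and proves Proposition 4.1. ∎

## 6. Proof of Theorem B

Suppose first that two lattices in $H$ have equal covolume. Their bounded fundamental domains give two tilings by sets of equal measure. Join two tiles when they overlap in positive measure. Comparing volumes verifies Hall's marriage condition in both directions. A perfect matching gives a bijection of the lattices with bounded displacement, and such a bijection is bilipschitz. This standard argument proves sufficiency.

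Conversely, suppose that $\Gamma$ and $\Lambda$ are bilipschitz equivalent. If $G$ has class at most two, then $G\cong H$ by Pansu's theorem, and a dilation matches the covolumes.

Otherwise, choose a smooth quasi-isometry $G\to H$ at bounded distance from the given bijection on $\Gamma$. Proposition 3.1 gives a flat limit $f'$ of its translates. Since the lattices are cocompact, the correspondingly translated bijections subconverge to a bijection $\beta:a\Gamma\to a'\Lambda$ at bounded distance from $f'$.

Use Lebesgue measure on $\mathfrak c$ as Haar measure on both groups. Flatness gives
$$a'\Lambda\cap\delta_{r(1-o(1))}B\ \subset\ \beta(a\Gamma\cap\delta_rB)\ \subset\ a'\Lambda\cap\delta_{r(1+o(1))}B.$$
The number of points of a lattice coset in $\delta_rB$ is asymptotic to the volume of this box divided by the covolume. Hence $\Gamma$ and $\Lambda$ have equal covolume. Theorem C supplies an isomorphism $\rho$ of determinant one, so $\rho(\Gamma)$ and $\Lambda$ have equal covolume in $H$. ∎

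## References

[AY] G. Antonelli, R. Young, *Ergodic maps and the cohomology of nilpotent Lie groups*, arXiv:2405.18598.

[BK] D. Burago, B. Kleiner, *Separated nets in Euclidean space and Jacobians of biLipschitz maps*, GAFA 8 (1998); *Rectifying separated nets*, GAFA 12 (2002).

[Bu] D. Burago, *Quasi-isometric lattices that are not bi-Lipschitz equivalent*, arXiv:2611.39122.

[CW] R. Coifman, G. Weiss, *Transference Methods in Analysis*, CBMS 31, AMS, 1977.

[Da] K. Das, *Integrable measure equivalence and Gromov's conjecture on nilpotent groups*, arXiv:2611.12009.

[DLT] T. Delabie, C. Llosa Isenrich, R. Tessera, *$L^p$ measure equivalence of nilpotent groups*, arXiv:2505.17865.

[Dy] T. Dymarz, *Bilipschitz equivalence is not equivalent to quasi-isometric equivalence for finitely generated groups*, Duke Math. J. 154 (2010).

[Fo] G. B. Folland, *Subelliptic estimates and function spaces on nilpotent Lie groups*, Ark. Mat. 13 (1975).

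[GK] T. Gotfredsen, D. Kyed, *Cohomological induction and uniform measure equivalence*, arXiv:1904.03862.

[Hö] L. Hörmander, *Hypoelliptic second order differential equations*, Acta Math. 119 (1967).

[Je] D. Jerison, *The Poincaré inequality for vector fields satisfying Hörmander's condition*, Duke Math. J. 53 (1986).

[LPT] C. Llosa Isenrich, G. Pallier, R. Tessera, *Cone-equivalent nilpotent groups with different Dehn functions*, Proc. London Math. Soc. 126 (2023).

[MST] M. Mukherjee, S. Samanta, S. Thandar, *Cohomology and multiplicative gaps for quasi-isometries of nilpotent groups*, arXiv:2610.13055.

[Pa] P. Pansu, *Croissance des boules et des géodésiques fermées dans les nilvariétés*, Ergodic Theory Dynam. Systems 3 (1983); *Métriques de Carnot–Carathéodory et quasiisométries des espaces symétriques de rang un*, Ann. of Math. 129 (1989).

[Sa] R. Sauer, *Homological invariants and quasi-isometry*, GAFA 16 (2006).

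[Sh] Y. Shalom, *Harmonic analysis, cohomology, and the large-scale geometry of amenable groups*, Acta Math. 192 (2004).

[Ta] N. Tanaka, *On differential systems, graded Lie algebras and pseudo-groups*, J. Math. Kyoto Univ. 10 (1970).

[Wh] K. Whyte, *Amenability, bilipschitz equivalence, and the von Neumann conjecture*, Duke Math. J. 99 (1999).

[Xi] X. Xie, *Quasiconformal maps on model filiform groups*, arXiv:1308.3027.
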